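\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title[The homotopy hypothesis for Trimble groupoids]{A counterexample to the homotopy hypothesis for Trimble's weak higher groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem*{thmN}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{conv}{Convention}

\newcommand{\Top}{\mathbf{Top}}
\newcommand{\Tr}{\mathbf{Tr}}
\newcommand{\Gpd}{\mathbf{Gpd}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\sq}{sq}
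\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Susp}{Susp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\begin{abstract}
The homotopy hypothesis is shown to be false for Trimble's weak $n$-groupoids for all $n\geq 24$, including $n=\omega$. The counterexample has two nontrivial homotopy groups, both of order two. It is built from free and cofree diagrams over a contractible monoid of reparametrizations. It is detected by a power operation which vanishes on the fundamental groupoid of every space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Presentation}
In 1999, Trimble gave a definition of weak $n$-category designed to make the fundamental $n$-groupoid $\Pi_nX$ of a space $X$ an example \cite[Definition~Tr]{Lei02}. A string of $r$ arrows has one composite for each continuous map $[0,1]\to[0,r]$ preserving the endpoints. These maps are not required to be monotone. The morphisms are the strict functors. Cheng and Leinster extended the definition to $n=\omega$ \cite{CL19}.

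Let $\Ho(\Gpd_n)$ be the category obtained from Trimble $n$-groupoids by inverting the equivalences. The \textit{homotopy hypothesis} for this definition asserts that $\Pi_n$ induces an equivalence from the homotopy category of $n$-types to $\Ho(\Gpd_n)$. The question is recorded as open in \cite{nF}. We answer it in the negative.

\begin{thmN} (Theorem~\ref{main})
Let $q\geq 6$ and $4q\leq n\leq\omega$. There exists a connected Trimble $n$-groupoid whose only nontrivial homotopy groups are $\pi_{q+3}\cong\pi_{4q}\cong\mathbb{Z}/2$ and which is not isomorphic in $\Ho(\Gpd_n)$ to $\Pi_nX$ for any space $X$.
\end{thmN}

In particular, no zig-zag of equivalences joins it to a fundamental $n$-groupoid. Changing the comparison functor does not help: for $n\geq24$, there is no equivalence between the two homotopy categories which preserves homotopy groups (Corollary~\ref{count}).

The construction starts from an idea of Gaucher \cite{Gau19}. A contractible topological monoid of reparametrizations has no homotopical effect on the spaces on which it acts continuously. The free diagram on a space remembers every reparametrization, and yet it is weakly equivalent to the constant diagram. Gaucher uses this to get rid of reparametrizations. We use it to store information in them without changing any homotopy group.

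Let $\U$ be a contractible monoid containing the reparametrizations of iterated loops allowed by Trimble's definition. The free $\U$-module on $\mathbb{Z}/2$ and the cofree $\U$-module on $K=K(\mathbb{Z}/2,m)$ have the homotopy types of $\mathbb{Z}/2$ and $K$. An equivariant bilinear form on the first with values in the second amounts to an arbitrary map $\kappa:\U\times\U\to K$. The associated Heisenberg group can be delooped to a Trimble groupoid as soon as $\kappa$ is symmetric on the pairs of reparametrizations with disjoint supports. Since reparametrizations can go backwards, the space of these pairs has more cohomology than a configuration space of two points.

It remains to see that this additional cohomology is visible in $\Ho(\Gpd_n)$. For this purpose, we prove a strict commutation law which holds in all Trimble categories. It yields a power operation which is zero for spaces and nonzero for a suitable $\kappa$.

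\subsection*{Motivation}
Strict higher groupoids do not model all homotopy types \cite{Sim98}. At the opposite end, a proof of the homotopy hypothesis for Grothendieck's $\infty$-groupoids, whose operations are freely generated, is given in the recent preprint \cite{OAI26}. We do not use that result. It does not apply to Trimble's theory, whose operations satisfy many equations. All these equations hold in spaces, so one could expect them to be harmless. The theorem shows that they are not.

The closest earlier results go in the positive direction. Cisinski \cite{Cis07}, building on Berger \cite{Ber02}, proves that a homotopy type can be recovered from its Batanin $\omega$-groupoid, so that the fundamental groupoid functor is faithful and conservative on homotopy categories. Cheng \cite{Che11} proves that Trimble $n$-categories are the algebras of a contractible globular operad which maps to Batanin's topological operad, and she proposes to use this operad to study the modelling of homotopy types. For a related semistrict definition, Cheng and Corner \cite{CC26} derive the expected braidings and symmetries on degenerate higher categories. None of these papers decides whether every Trimble groupoid comes from a space.

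\subsection*{Outline of the paper}
Section~\ref{prereq} recalls the definitions and states the results quoted from the literature. Section~\ref{classifying} constructs the classifying space of a Trimble groupoid. Section~\ref{symmetric} proves the commutation law. Section~\ref{invariant} turns it into an invariant and shows that this invariant vanishes for spaces. Section~\ref{delooping} introduces the monoid $\U$ and builds Trimble groupoids from groups on which it acts. Section~\ref{cohomology} constructs $\kappa$. These pieces are put together in Section~\ref{mainsection}. Section~\ref{conclusion} discusses the scope of the result.

\subsection*{Acknowledgments}
Besides the idea described above, we take from \cite{Gau19} a theorem of Lawson, which is the input of Section~\ref{classifying}. That section adapts Segal's delooping \cite{Seg74}, and its conclusion is the analogue of Cisinski's. The commutation law is a relative of the Eckmann--Hilton argument. The class $\eta$ of Section~\ref{cohomology} is an equivariant form of the classical Hopf invariant defined by ordered pairs of times \cite{BS67}.

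\section{Notations, conventions and prerequisites}
\label{prereq}

\begin{itemize}
\item $\Top$ is the cartesian closed category of $\Delta$-generated spaces. Replacing a space by its $\Delta$-generated coreflection changes neither its fundamental groupoids nor its weak homotopy type.
\item $\mathcal{S}$ is the $\infty$-category of spaces, and $\tau_{\leq n}$ is the Postnikov truncation.
\item $I=[0,1]$, and $\cl(t)=\max(0,\min(t,1))$.
\item $X(x,y)$ is the space of paths from $x$ to $y$ in a space $X$.
\item A point of $\Omega^kX=\Omega(\Omega^{k-1}X)$ is a based map on $\Sp^k=I^k/\partial I^k$. The variable $t_k$ is that of the outermost loop.
\item The \textit{support} of a based map is the set of points not sent to the base point.
\item $E(r)$ is the convex space of continuous maps $e:I\to[0,r]$ with $e(0)=0$ and $e(1)=r$. These spaces form a nonsymmetric operad under substitution, and $E(0)$ is a point. We write $\mu_r(t)=rt$.
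\item The \textit{components} of $e\in E(r)$ are the maps $e^{(i)}=\cl(e-i+1)\in E(1)$.
\item Homology and cohomology have coefficients in $\F$, and $C_2$ is the group of order two.
\end{itemize}

\begin{defn}\label{deftr} \cite{Lei02,Che11,CL19}
Categories $\Tr_n$ with finite products, and functors $\Pi_n:\Top\to\Tr_n$ preserving them, are defined recursively. For $n=0$, they are the category of sets and $\pi_0$. An object $A$ of $\Tr_n$, called a \textit{Trimble $n$-category}, consists of a set of objects, of hom-objects $A(x,y)\in\Tr_{n-1}$, and of morphisms
\[\Pi_{n-1}E(r)\times A(x_0,x_1)\times\dots\times A(x_{r-1},x_r)\longrightarrow A(x_0,x_r)\qquad(r\geq0)\]
compatible with the composition and the unit of $E$. The morphisms of $\Tr_n$, called \textit{functors}, preserve this structure strictly. The objects of $\Pi_nX$ are the points of $X$, its hom-objects are the $\Pi_{n-1}(X(x,y))$, and its compositions come from the action of $E$ on paths. For $n=\omega$, the same clauses are read coinductively, with $\omega-1=\omega$.
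\end{defn}

The subscript of $\Pi$ is often omitted. An object of $A$ is the same thing as a functor from the terminal object $\mathbf{1}$ to $A$. The nullary composition gives an object $1_x$ of $A(x,x)$, also written $1$. For a pointed Trimble category, we set $\Omega(A,x)=(A(x,x),1_x)$. The functor $\Omega$ preserves products, and $\Omega\Pi=\Pi\Omega$.

Let $\pi_0A$ be the quotient of the set of objects of $A$ which identifies $x$ and $y$ whenever $A(x,y)$ is nonempty; for $n=0$, let $\pi_0A=A$. The functor $\pi_0$ preserves finite products. For finite $k\leq n$, define $\tau_k:\Tr_n\to\Tr_k$ by $\tau_0=\pi_0$ and by applying $\tau_{k-1}$ to the hom-objects. Then $\tau_k\Pi_n=\Pi_k$, and $\tau_1A$ is an ordinary category. Let $\tau_\omega$ be the identity.

\begin{defn}
Every set is a \textit{groupoid}, and the \textit{equivalences} of sets are the bijections. For $0<n<\omega$, an object $A$ of $\Tr_n$ is a groupoid if $\tau_1A$ and all $A(x,y)$ are groupoids. A functor between groupoids is an equivalence if it is onto on $\pi_0$ and is an equivalence on each hom-object. For $n=\omega$, both properties are required after applying every $\tau_k$ with $k$ finite. The full subcategory of groupoids is denoted by $\Gpd_n$. The \textit{homotopy groups} of a groupoid are $\pi_k(A,x)=\pi_0\Omega^k(A,x)$.
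\end{defn}

By induction, each $\Pi_nX$ is a groupoid, and each $\tau_k$ preserves groupoids and equivalences. The following five results are used without proof.

\begin{itemize}
\item[(F1)] (T. Lawson, \cite[Theorem~8.1]{Gau19}) The discrete monoid $\mathcal{M}$ of nondecreasing elements of $E(1)$ has a contractible classifying space.
\item[(F2)] (V. Hinich, \cite[Lemma~1.3.6]{Hin16} and \cite{Hin24}) Let $\rho:\mathcal{A}\to\mathcal{B}$ be a functor between small categories. Suppose that the category of lifts of every chain $[p]\to\mathcal{B}$ is weakly contractible. Then $\mathcal{B}$ is the $\infty$-categorical localization of $\mathcal{A}$ at the maps inverted by $\rho$. In particular, restriction along $\rho$ or $\rho^{op}$ does not change homotopy colimits.
\item[(F3)] (\cite[Section~1.1]{Lur09b} and \cite[Corollary~6.1.3.20]{Lur09a}) Let $\X$ be a Segal space whose homotopy category is a groupoid. Then $\X_0\to|\X|$ is onto on $\pi_0$, and $\X$ is its \v{C}ech nerve in $\mathcal{S}$.
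\item[(F4)] (F. Cohen, \cite[Chapter~III, Section~3]{CLM76}) For $k\geq2$, the stabilization map $\Omega^k\Sp^k\to\Omega^\infty\Sp^\infty$ is injective in homology modulo $2$.
\item[(F5)] Let $K$ be the geometric realization of the simplicial vector space $K(\F,m)$. For a metrizable space $Z$, homotopy classes of maps $Z\to K$ correspond naturally to classes in the \v{C}ech cohomology $\check{H}^m(Z)$ \cite{Hub61}. The space $K$ is an absolute neighborhood extensor for metrizable spaces \cite{Dug52}. Thus, by Borsuk's homotopy extension theorem, a null-homotopic map from a closed subspace of $Z$ to $K$ extends to $Z$.
\end{itemize}

\begin{conv}
We fix an integer $q\geq6$ and we set $j=q+2$ and $m=3q-3$. Note that $j+1+m=4q$.
\end{conv}

\section{The classifying space of a Trimble groupoid}
\label{classifying}

\begin{nota}
The objects of the category $\R$ are the integers $k\geq0$. A map from $k'$ to $k$ is a nondecreasing continuous map $[0,k']\to[0,k]$ taking integers to integers. Restriction to the integers gives a functor $\rho$ from $\R$ to the simplex category $\Delta$.
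\end{nota}

\begin{prop}\label{loc}
The functor $\rho$ satisfies the hypothesis of {\rm(F2)}.
\end{prop}

\begin{proof}
Consider a chain $[k_0]\to\dots\to[k_p]$. A lift is a chain $(f_1,\dots,f_p)$ of $\R$. A map from it to a lift $(f'_1,\dots,f'_p)$ is a family of elements $g_i\in\mathcal{M}^{k_i}$ such that $g_if_i=f'_ig_{i-1}$. For $p=0$, we get the monoid $\mathcal{M}^{k_0}$, and (F1) applies.

For $p>0$, forgetting $f_1$ and $g_0$ is an opfibration: the maps with $g_0=\id$ are cocartesian. Each fiber is a product of $k_0$ categories. The objects of one factor are the nondecreasing elements of some $E(r)$, and its maps $e\to e'$ are the $g\in\mathcal{M}$ with $e=e'g$. If $r>0$, then $\mu_r$ is a terminal object. If $r=0$, the factor is $\mathcal{M}$. So the fibers are weakly contractible. We conclude by Quillen's Theorem~A and by induction on $p$.
\end{proof}

\begin{thm}\label{phi}
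For each finite $n$, there is a functor $\Phi_n$ from $\Gpd_n$ to simplicial sets which, viewed as a functor to $\mathcal{S}$, has the following properties.
\begin{enumerate}
\item It preserves finite products.
\item There is a natural bijection $\pi_0A\cong\pi_0\Phi_nA$. For $n\geq1$, the space $\Phi_{n-1}(A(x,y))$ is naturally equivalent to the space of paths from $x$ to $y$ in $\Phi_nA$, and the compositions with parameters $\mu_r$, $r\geq0$, correspond to concatenation.
\item It takes equivalences to equivalences.
\item The functor $\Phi_n\Pi_n:\Top\to\mathcal{S}$ is equivalent to $\tau_{\leq n}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Phi_0A$ be the discrete simplicial set $A$. For $n\geq1$, set
\[\X^A_k=\coprod_{x_0,\dots,x_k}\Phi_{n-1}\big(A(x_0,x_1)\times\dots\times A(x_{k-1},x_k)\big).\]
The restriction of a map of $\R$ to a unit interval is, up to translation, an element of some $E(r)$. Composing with these parameters makes $\X^A$ a functor on $\R^{op}$. Let $\Phi_nA$ be its Bousfield--Kan homotopy colimit.

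The space $E(1)$ is contractible. Properties (1) and (4) for $n-1$ therefore show that each element of $\mathcal{M}$ acts on $\Phi_{n-1}(A(x,y))$ by a map homotopic to the identity. Hence $\X^A$ inverts the maps inverted by $\rho$. By Proposition~\ref{loc}, it descends to a simplicial object of $\mathcal{S}$ whose realization is $\Phi_nA$. This simplicial object is a Segal space by (1) for $n-1$, and its homotopy category is the groupoid $\tau_1A$. Then (F3) gives (2), which gives (3) by induction. Property (1) holds because realization preserves finite products.

For a space $X$, let $P^X_k$ be the disjoint union of the spaces $X(x_0,x_1)\times\dots\times X(x_{k-1},x_k)$. This is again a functor on $\R^{op}$ which descends to a Segal space as in (F3). By induction, $\X^{\Pi_nX}$ is naturally equivalent to $\tau_{\leq n-1}P^X$. Concatenation maps $P^X$ to the diagram $k\mapsto\Map([0,k],X)$, which is equivalent to the constant diagram $X$. We obtain natural maps
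\[X\longleftarrow\hocolim P^X\longrightarrow\Phi_n\Pi_nX\]
in $\mathcal{S}$. By (F3), both are onto on $\pi_0$. On path spaces, the first is an equivalence and the second is the $(n-1)$-truncation. This proves (4).
\end{proof}

The subscript of $\Phi$ is omitted from now on.

\section{A strictly symmetric operation on iterated loops}
\label{symmetric}

In this section, the Trimble categories are arbitrary, of dimension large enough for the loop objects to be defined.

Let $B$ be a pointed Trimble category, let $1\leq d\leq k$ and let $e\in E(r)$. The composition $\Pi E(r)\times(\Omega^dB)^r\to\Omega^dB$ is constant with value $1$ on $\Pi E(r)\times\mathbf{1}$, because $E(0)$ is a point. We apply $\Omega^{k-d}$ to it at the object $(e,1,\dots,1)$. The result is a functor
\[\Pi\big(\Omega^{k-d}(E(r),e)\big)\times(\Omega^kB)^r\longrightarrow\Omega^kB,\qquad(\zeta,y_1,\dots,y_r)\longmapsto\zeta\bullet_d(y_1,\dots,y_r).\]
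We view $\zeta$ as a function of $(t_{d+1},\dots,t_k)$. It takes the fixed value $e$ on the boundary of the cube. For $d=k$, it ranges over all of $E(r)$.

\begin{conv}
Formulas written with elements describe functors. A variable stands for a functor from an arbitrary test object, and a continuous map between spaces of parameters stands for its image under $\Pi$. All the equalities of this section are equalities of functors.
\end{conv}

Three rules follow directly from the definition.
\begin{itemize}
\item[(R1)] The operations $\bullet_d$ commute with pointed functors. In particular, they are computed componentwise in a product, and $\zeta\bullet_d(1,\dots,1)=1$.
\item[(R2)] If $y$ is in position $i$, then $\zeta\bullet_d(1,\dots,y,\dots,1)=\zeta^{(i)}\bullet_dy$.
\item[(R3)] If $B=\Pi Z$, then $\bullet_d$ comes from the continuous operation on $\Omega^kZ$ which concatenates the $y_i$ in the variable $t_d$ and then replaces $t_d$ by $\zeta(t_{d+1},\dots,t_k)(t_d)$.
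\end{itemize}

\begin{nota}
For $x\in[-1,1]$, define $c_x\in E(1)$ by $c_x(t)=\cl(3t-1-x)$. Let $c=c_0$ and $c^2=c\circ c$. If $x'-x\geq1$, then $c_x+c_{x'}$ is an element of $E(2)$ with components $c_x$ and $c_{x'}$. Define
\[\phi_ky=c\bullet_k(\cdots(c\bullet_1y)),\qquad\sigma(t_1,\dots,t_k)=\max_i\dist(3t_i,[1,2]).\]
\end{nota}

On a loop space, $\phi_k$ is the precomposition with $c^{\times k}$: it shrinks a loop to the middle cube. The function $\sigma:I^k\to I$ equals $1$ on $\partial I^k$. If $\sigma(t)>0$, then $c^{\times k}(t)\in\partial I^k$. The next proposition says that a parameter can be moved outside the middle cube without any effect.

\begin{prop}\label{pause}
Let $C$ be a pointed Trimble category. Let $F:\Pi Z\times C\to C$ be a functor whose restriction to $\Pi Z\times\mathbf{1}$ is constant at the base object. Write $F$ also for the functors induced on iterated hom-objects. Then, for every path $\beta:I\to Z$ and for $y$ in $\Omega^kC$,
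\[F(\beta\circ\sigma,\phi_ky)=\phi_kF(\beta(0),y),\]
where $\beta(0)$ denotes the constant $k$-fold loop.
\end{prop}

\begin{proof}
Let $k=1$. Then $\beta\circ\sigma=\mu_3(\overline{\beta},\beta(0),\beta)$, where $\overline{\beta}$ is the reversed path. By (R2), $\phi_1y=\mu_3(1,y,1)$. Since $F$ preserves compositions, the left-hand side is
\[\mu_3\big(F(\overline{\beta},1),F(\beta(0),y),F(\beta,1)\big)=\mu_3\big(1,F(\beta(0),y),1\big)=\phi_1F(\beta(0),y).\]

Let $k>1$. Define a path $\beta'$ in $Z'=\Omega^{k-1}(Z,\beta(1))$ by $\beta'(s)(t)=\beta(\max(s,\sigma(t)))$. The $k$-fold loop $\beta\circ\sigma$ of $Z$ is the loop $\beta'\circ\sigma$ of $Z'$, and $\beta'(0)$ is the $(k-1)$-fold loop $\beta\circ\sigma$. We have $\phi_ky=c\bullet_ky'$ with $y'=(\Omega\phi_{k-1})(y)$. The case $k=1$, applied to $\Omega^{k-1}F:\Pi Z'\times\Omega^{k-1}C\to\Omega^{k-1}C$, gives
\[F(\beta\circ\sigma,\phi_ky)=c\bullet_kF(\beta'(0),y').\]
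Applying $\Omega$ to the equality for $k-1$ gives $F(\beta'(0),y')=(\Omega\phi_{k-1})(F(\beta(0),y))$, and the result follows.
\end{proof}

We now define a family of reparametrizations which go forwards, backwards, and forwards again.

\begin{nota}\label{zigzag}
Let $\Sigma$ be the boundary of the cube $I^2\times[-\frac12,\frac12]^{q-1}$, with the involution $(g,h,p)\mapsto(h,g,-p)$. Its fixed points are $P_-=(0,0,0)$ and $P_+=(1,1,0)$. Let $\Sigma^-=\{g+h\leq1\}$ and $\Sigma^+=\{g+h\geq1\}$. Radial projection identifies $\Sigma$ with a round $q$-sphere with poles $P_\pm$ and hemispheres $\Sigma^\pm$. The involution is antipodal on the equator $S^{q-1}$. For $v\in S^{q-1}$, let $\ell_v$ be the meridian from $P_-$ to $P_+$ through $v$, run at constant speed.

Let $M=(S^{q-1})^3$, with the free involution $\theta\mapsto-\theta$. It is a closed manifold of dimension $m$. For $\theta=(\theta_1,\theta_2,\theta_3)\in M$, consider the path
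\[z_\theta=(g_\theta,h_\theta,p_\theta)=\mu_3(\ell_{\theta_1},\overline{\ell}_{\theta_2},\ell_{\theta_3}):I\longrightarrow\Sigma.\]
We have $g_\theta\in E(1)$, $g_{-\theta}=h_\theta$, $p_{-\theta}=-p_\theta$ and $p_\theta(0)=p_\theta(1)=0$.
\end{nota}

Choose a continuous map $\chi:I\to I$ which is $0$ at both ends and $1$ on $[\frac16,\frac56]$. Define $u_\theta:I^q\to I^q$ by $u_\theta(t)_q=g_\theta(t_q)$ and, for $d<q$, by
\[u_\theta(t)_d=c_x(t_d)\quad\text{with}\quad x=\chi(t_{d+1})\cdots\chi(t_{q-1})\,p_{\theta,d}(t_q).\]
The $d$-th coordinate has the form $\zeta_d(t_{d+1},\dots,t_q)(t_d)$. For $d<q$, the factors $\chi$ ensure that $\zeta_d$ belongs to $\Omega^{q-d}(E(1),c)$. Thus $u_\theta^*y=\zeta_1\bullet_1(\cdots(\zeta_q\bullet_qy))$ defines a functor $\Pi M\times\Omega^qC\to\Omega^qC$, natural in the pointed Trimble category $C$. On a loop space, it is the precomposition with $u_\theta$.

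For all $\theta$ and $t$, we have
\begin{equation}\label{disjoint}
u_\theta(t)\in\partial I^q\quad\text{or}\quad u_{-\theta}(t)\in\partial I^q.
\end{equation}
Indeed, if $t_d\notin[\frac16,\frac56]$ for some $d<q$, both assertions hold. Otherwise all factors $\chi$ equal $1$. Since $z_\theta(t_q)$ lies in $\Sigma$, either one of $g_\theta(t_q)$, $h_\theta(t_q)$ is $0$ or $1$, or $p_{\theta,d}(t_q)=\pm\frac12$ for some $d$. In the last case, $c_{1/2}(t_d)$ and $c_{-1/2}(t_d)$ cannot both lie in $(0,1)$. The same discussion shows that the self-map of $\Sp^q$ induced by $u_\theta$ is unchanged if the factors $\chi$ are omitted.

By \eqref{disjoint}, one of $\sigma(u_\theta(t))$ and $\sigma(u_{-\theta}(t))$ equals $1$. Both equal $1$ on $\partial I^q$. Hence
\[\zeta_\theta(t)=c_{-\sigma(u_\theta(t))}+c_{\sigma(u_{-\theta}(t))}\]
defines a continuous map from $M$ to $\Omega^q(E(2),c_{-1}+c_1)$. For $a,b$ in $\Omega^{q+1}B$, we set
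\[o_\theta(a,b)=\zeta_\theta\bullet_1(u_\theta^*\phi_qa,\;u_{-\theta}^*\phi_qb).\]
Here $u_\theta^*$ and $\phi_q$ are the operations of $\Omega^qC$ for $C=\Omega B$. We say that $a$ and $b$ \textit{commute} if $o_\theta(a,b)=o_{-\theta}(b,a)$, where $\theta$ is a variable of $\Pi M$. By (R1), commutation is preserved by pointed functors and can be checked componentwise in a product.

\begin{prop}\label{commute}
The elements $a$ and $b$ commute if $B=\Pi Z$ for a pointed space $Z$. They also commute, for any $B$, if one of them is $1$.
\end{prop}

\begin{proof}
Let $B=\Pi Z$. By (R3), it suffices to compare two continuous maps. The value of $o_\theta(a,b)$ at $(s,t)\in I\times I^q$ is
\begin{equation}\label{value}
\begin{cases}
a\big(c(s),c^{\times q}(u_\theta(t))\big)&\text{if }\sigma(u_\theta(t))=0,\\
b\big(c(s),c^{\times q}(u_{-\theta}(t))\big)&\text{if }\sigma(u_{-\theta}(t))=0,\\
\text{the base point}&\text{otherwise.}
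\end{cases}
\end{equation}
This is invariant under $(\theta,a,b)\mapsto(-\theta,b,a)$.

For the second assertion, we may assume by symmetry that $b=1$. Let $F:\Pi E(1)\times C\to C$ be the unary composition of $C=\Omega B$, and let $\beta_\pm(s)=c_{\pm s}$. By (R2),
\[o_\theta(a,1)=F(\beta_-\circ\sigma\circ u_\theta,u_\theta^*\phi_qa),\qquad o_{-\theta}(1,a)=F(\beta_+\circ\sigma\circ u_\theta,u_\theta^*\phi_qa).\]
By (R3), $\beta_\pm\circ\sigma\circ u_\theta=u_\theta^*(\beta_\pm\circ\sigma)$. By (R1), $u_\theta^*$ commutes with the functor $F$, pointed at $(c_{\pm1},1)$. The two elements are therefore $u_\theta^*F(\beta_\pm\circ\sigma,\phi_qa)$. By Proposition~\ref{pause}, both equal $u_\theta^*\phi_qF(c,a)$.
\end{proof}

\begin{nota}
For $a,b$ in $\Omega^jB=\Omega^{q+1}(\Omega B)$, let $S_\theta(a,b)=o_\theta(\phi_ja,\phi_jb)$, where $o_\theta$ is the operation associated with $\Omega B$. Let
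\[U_\theta=c\times c^2\times\big((c^2)^{\times q}\circ u_\theta\big):I^j\longrightarrow I^j.\]
\end{nota}

The map $U_\theta$ takes each face of the cube to itself, so it induces a self-map of $\Sp^j$. By \eqref{disjoint}, the supports of $U_\theta$ and $U_{-\theta}$ are disjoint.

\begin{thm}\label{sym}
The functor $S:\Pi M\times\Omega^jB\times\Omega^jB\to\Omega^jB$ is natural in the pointed Trimble category $B$ and satisfies
\[S_\theta(a,b)=S_{-\theta}(b,a).\]
For $B=\Pi Z$, the loop $S_\theta(a,b)$ is $a\circ U_\theta$ on the support of $U_\theta$, it is $b\circ U_{-\theta}$ on the support of $U_{-\theta}$, and it is the base point elsewhere.
\end{thm}

\begin{proof}
Naturality comes from (R1), and the last assertion comes from \eqref{value}. Let $C=\Omega B$. We must show that $\phi_ja$ and $\phi_jb$ commute in $\Omega^{q+1}C$. Consider the binary composition $\Pi E(2)\times C\times C\to C$, pointed at $(c_{-1}+c_1,1,1)$. The $(q+1)$-fold loop object of its source contains the elements
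\[\widetilde{a}=(c_{-\sigma}+c_1,\;\phi_{q+1}a,\;1),\qquad\widetilde{b}=(c_{-1}+c_\sigma,\;1,\;\phi_{q+1}b).\]
They commute in each of the three factors by Proposition~\ref{commute}. So their images commute. By (R2) and Proposition~\ref{pause}, these images are
\[c_{-\sigma}\bullet_1\phi_{q+1}a=\phi_{q+1}(c\bullet_1a)=\phi_ja\qquad\text{and}\qquad c_\sigma\bullet_1\phi_{q+1}b=\phi_jb.\qedhere\]
\end{proof}

\section{An invariant of Trimble groupoids}
\label{invariant}

Let $B$ be a pointed object of $\Gpd_{j+m}$, and let $Y=\Omega^jB$. By Theorem~\ref{sym}, the functor $(\theta,a)\mapsto S_\theta(a,a)$ from $\Pi M\times Y$ to $Y$ is strictly invariant under $C_2$. We apply $\Phi$. By Theorem~\ref{phi}, the source becomes $\tau_{\leq m}M\times\Phi Y$, equivariantly, with the trivial action on $\Phi Y$. We precompose with $M\to\tau_{\leq m}M$ and take homotopy orbits. Since the action on $M$ is free, we obtain a map
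\[M/C_2\times\Phi Y\longrightarrow\Phi Y.\]

\begin{defn}
For $a\in\pi_0Y$, let $\sq_B(a)\in H_m(\Phi Y)$ be the image of the fundamental class of $M/C_2\times\{a\}$ under this map.
\end{defn}

The function $\sq_B$ is natural for pointed functors. Now let $A\in\Gpd_{4q}$, and let $x$ be an object of $A$. Taking $B=\Omega(A,x)$ and using Theorem~\ref{phi}(2), we get a function
\[\sq_{A,x}:\pi_{j+1}(\Phi A,x)\longrightarrow H_m\big(\Omega^{j+1}(\Phi A,x)\big).\]
Its source and its target are the values at $x$ of local systems of sets on $\Phi A$. The reason for passing to $\Omega(A,x)$ first is to make the next proposition true.

\begin{prop}\label{local}
The functions $\sq_{A,x}$ define a morphism $\sq_A$ of local systems on $\Phi A$, natural in $A$.
\end{prop}

\begin{proof}
Naturality in $A$ is clear. Let $f$ be an object of $A(x,y)$ and let $f'=\mu_3(1_x,f,1_y)$. The functors $\mu_3(-,f,1_y)$ and $\mu_3(1_x,f,-)$ are pointed functors
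\[\Omega(A,x)\longrightarrow(A(x,y),f')\longleftarrow\Omega(A,y).\]
By Theorem~\ref{phi}(2), $\Phi$ takes them to the two concatenations with the path $f$, which are equivalences. The resulting based map $\Omega(\Phi A,x)\to\Omega(\Phi A,y)$ is freely homotopic to the conjugation by $f$. Since its target is a loop space, it is also based homotopic to it. The naturality of $\sq_B$ in $B$ now shows that transport along $f$ takes $\sq_{A,x}$ to $\sq_{A,y}$. Finally, every component of $\Phi A$ contains an object, and every path between two objects is homotopic to some $f$.
\end{proof}

\begin{cor}\label{invariance}
If $A$ and $A'$ are isomorphic in $\Ho(\Gpd_{4q})$, then $\sq_A=0$ if and only if $\sq_{A'}=0$.
\end{cor}

\begin{proof}
Consider the pairs $(X,s)$ made of a homotopy type and of a morphism of local systems $s:\pi_{j+1}(X,-)\to H_m(\Omega^{j+1}(X,-))$. They form a category whose maps are the homotopy classes of maps commuting with $s$. Such a map is invertible as soon as it is an equivalence of spaces. By Proposition~\ref{local} and Theorem~\ref{phi}(3), $A\mapsto(\Phi A,\sq_A)$ is a functor which inverts the equivalences. So it factors through $\Ho(\Gpd_{4q})$.
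\end{proof}

\begin{thm}\label{vanish}
If $A=\Pi_{4q}X$ for a space $X$, then $\sq_A=0$.
\end{thm}

\begin{proof}
Two based maps with disjoint supports can be glued into a single one. Let $f:M/C_2\to\Omega^j\Sp^j$ take $\pm\theta$ to the map glued from $U_\theta$ and $U_{-\theta}$. For $a:\Sp^j\to\Omega(X,x)$, Theorem~\ref{sym} gives $S_\theta(a,a)=a\circ f(\pm\theta)$. By Theorem~\ref{phi}(4), it suffices to prove that $f_*[M/C_2]=0$. By (F4), we may first compose $f$ with the suspension map to $\Omega^{j+q}\Sp^{j+q}$. The composite is glued from
\[U_\theta\times\id_{I^q}\quad\text{and}\quad U_{-\theta}\times\id_{I^q}.\]

Let $v\in\mathbb{R}^q$ be the positive multiple of $\theta_2$ with $\max_i|v_i|=\frac12$, and let $W_\theta=c_{v_1}\times\dots\times c_{v_q}$. The supports of $W_\theta$ and $W_{-\theta}$ are disjoint. We first deform the second factors linearly from the identity to $W_\theta$ and $W_{-\theta}$. The supports stay disjoint because of the first factors. We then deform the first factors linearly to the identity. The supports stay disjoint because of the second factors.

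All the maps involved take each face to itself, and the homotopy is invariant under $\theta\mapsto-\theta$. It ends with a map which depends only on $\pm\theta_2\in\mathbb{R}P^{q-1}$. Since $m>q-1$, the fundamental class goes to zero.
\end{proof}

\section{Deloopings of diagrams over a contractible monoid}
\label{delooping}

\begin{defn}
Let $\U_0$ consist of the identity of $\Sp^0$. Let $\Susp\U_{k-1}$ be the unreduced suspension of $\U_{k-1}$, whose points are written $[u,g]$ with $g\in I$. Let $\U_k$ be the space of paths in $\Susp\U_{k-1}$ from the pole $g=0$ to the pole $g=1$. An element $\gamma$ of $\U_k$ induces the based self-map of $\Sp^k=\Sp^{k-1}\wedge\Sp^1$ given by
\[(t',t_k)\longmapsto(u(t'),g)\qquad\text{where }\gamma(t_k)=[u,g].\]
\end{defn}

\begin{prop}\label{monoid}
An element of $\U_k$ has nonempty support and is determined by the induced self-map of $\Sp^k$. Under composition of these maps, $\U_k$ is a contractible topological monoid. For a continuous map $\zeta:I^{k-d}\to E(1)$, the map which replaces $t_d$ by $\zeta(t_{d+1},\dots,t_k)(t_d)$ belongs to $\U_k$ and depends continuously on $\zeta$.
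\end{prop}

\begin{proof}
All assertions are proved by induction on $k$. Let $O$ be the nonempty open set of times at which $\gamma$ is not a pole. It is the projection of the support on the last coordinate. So the self-map determines $O$, and it determines $\gamma$ on $O$, hence the coordinate $g$ on the closure of $O$. Each component of the complement of this closure has an endpoint in the closure, and $g$ is constant on it. Thus $\gamma$ is determined.

If $\gamma'(t)=[u',g']$ and $\gamma(g')=[u,g]$, then the composite $\gamma\gamma'$ is the path $t\mapsto[uu',g]$. It depends continuously on $(\gamma,\gamma',t)$, because products preserve quotient maps in $\Top$. A contraction of $\U_{k-1}$ deforms the identity of $\U_k$ to a map which factors through the convex space $E(1)$. So $\U_k$ is contractible.

The last map is the path $t\mapsto[\id,\zeta(t)]$ if $d=k$. If $d<k$, it is the path $t\mapsto[u_t,t]$, where $u_t\in\U_{k-1}$ is associated with $\zeta(-,t)$.
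\end{proof}

\begin{nota}
Let $\D_k\subset\U_k\times\U_k$ be the set of pairs with disjoint supports. The group $C_2$ acts freely on it by exchanging the factors. We write $\U=\U_j$ and $\D=\D_j$.
\end{nota}

By Proposition~\ref{monoid}, $\theta\mapsto(U_\theta,U_{-\theta})$ is a continuous equivariant map $M\to\D$.

\begin{thm}\label{deloop}
Let $G$ be a group in $\Top$ with a continuous right action of $\U$ by endomorphisms. Suppose that $yu$ and $y'v$ commute in $G$ for all $y,y'\in G$ and all $(u,v)\in\D$. Then there is a Trimble $\omega$-groupoid $A$ with a single cell in each dimension $\leq j$ such that $\Omega^{j+1}A=\Pi_\omega G$, and such that the operation $S$ of $\Omega A$ is the image under $\Pi_\omega$ of the map
\[(\theta,a,b)\longmapsto(aU_\theta)(bU_{-\theta}).\]
\end{thm}

\begin{proof}
The sets of based maps $\Sp^j\to\bigvee_r\Sp^j$ form a symmetric operad which acts on all $j$-fold loop spaces. Two of its elements are equal if they act in the same way on all these spaces, as one sees by evaluating them on the inclusions of the summands. Let $\mathcal{O}$ be the suboperad of maps whose $r$ components belong to $\U$. An element of $\mathcal{O}(r)$ is thus a family $(u_1,\dots,u_r)$ of elements of $\U$ with pairwise disjoint supports. The formula
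\[(u_1,\dots,u_r)\cdot(y_1,\dots,y_r)=(y_1u_1)\cdots(y_ru_r)\]
makes $G$ an $\mathcal{O}$-algebra. Indeed, it is compatible with composition because $\U$ acts by endomorphisms, and with permutations because the factors commute. The same commutation shows that the multiplication $G\times G\to G$ is a map of $\mathcal{O}$-algebras.

Run the recursion of Definition~\ref{deftr} starting from $\Top$ and its identity functor, instead of sets and $\pi_0$. This gives categories $\Tr_k^{top}$ and functors $\Pi_k^{top}$. By induction on $k$, applying $\Pi_\omega$ to the spaces of $k$-cells defines a product-preserving functor $\Tr_k^{top}\to\Tr_\omega$ which takes $\Pi_k^{top}Z$ to $\Pi_\omega Z$.

An object of $\Tr_j^{top}$ with a single cell in each dimension $<j$ is a space with continuous operations $\zeta\bullet_d(y_1,\dots,y_r)$ for $1\leq d\leq j$. The parameter $\zeta$ ranges over the spaces of top cells of $\Pi_{j-d}^{top}E(r)$, which are certain maps $I^{j-d}\to E(r)$. The axioms say that each $\bullet_d$ is an operad action and that, for $d<d'$, the operation $\bullet_d$ preserves the compositions $\bullet_{d'}$, performed simultaneously on $\zeta$ and on the $y_i$. Once the parameters are fixed, each axiom equates two composites of operations in which every variable $y_i$ occurs exactly once.

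These axioms hold in $\Omega^jZ$ for every pointed space $Z$, since they hold in $\Pi_j^{top}Z$. There, the operations are given by elements of $\mathcal{O}$, by Proposition~\ref{monoid}. So the axioms are equalities in $\mathcal{O}$, and they hold in $G$. The operations of $G$ are continuous by Proposition~\ref{monoid} again. We have obtained an object of $\Tr_j^{top}$, and the multiplication of $G$ makes it a monoid.

Its image $B$ in $\Tr_\omega$ is a monoid with $\Omega^jB=\Pi_\omega G$. Let $A$ have one object, with hom-object $B$, and let its compositions be the multiplications of $B$, independently of the parameter in $\Pi_\omega E(r)$. Since $\U$ is path-connected, the operation $\mu_2\bullet_j$ induces the group law on $\pi_0G$. Hence $A$ is a groupoid. Finally, $S_\theta$ is a composite of operations $\bullet_d$. By Theorem~\ref{sym}, this composite is the element $(U_\theta,U_{-\theta})$ of $\mathcal{O}(2)$.
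\end{proof}

\section{The cohomology of pairs with disjoint supports}
\label{cohomology}

Let $K$ be the Eilenberg--Mac Lane space of (F5). It is an $\F$-vector space in $\Top$. This section proves the following statement.

\begin{thm}\label{kappa}
There exists a continuous map $\kappa:\U\times\U\to K$ such that $\kappa(u,v)=\kappa(v,u)$ for all $(u,v)\in\D$, and such that the map
\[M/C_2\longrightarrow K,\qquad\pm\theta\longmapsto\kappa(U_\theta,U_{-\theta})\]
is nonzero on $H_m$.
\end{thm}

In order to use (F5), we pass to coarser topologies which are metrizable. Define Banach spaces by $V_0=0$ and $V_k=C^0(I,V_{k-1}\times\mathbb{R})$. A continuous injection $\U_{k-1}\to V_{k-1}$ gives a continuous injection
\[\Susp\U_{k-1}\longrightarrow V_{k-1}\times\mathbb{R},\qquad[u,g]\longmapsto(g(1-g)u,g),\]
and hence a continuous injection $\U_k\to V_k$. In this section, $\U_k$ and $\Susp\U_{k-1}$ carry the induced metrics. The coordinate $g$ is continuous, $u$ is continuous where $0<g<1$, and the evaluation of paths is continuous. It suffices to construct $\kappa$ for this topology.

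Let $X_k\subset(\Susp\U_{k-1})^2$ be the set of pairs $([u,g],[v,h])$ such that $g\in\{0,1\}$, or $h\in\{0,1\}$, or $(u,v)\in\D_{k-1}$. Then $\D_k$ is the set of paths in $X_k$ from the point $g=h=0$ to the point $g=h=1$. Starting from $\D_0=\varnothing$, an induction shows that $X_k$ and $\D_k$ are closed. Let $X_k^-$ and $X_k^+$ be the subsets of $X_k$ where $g+h\leq1$ and $g+h\geq1$ respectively.

\begin{nota}
For a metrizable $C_2$-space $Z$, let $H^*_{C_2}(Z)=\check{H}^*((Z\times S^N)/C_2)$, where $S^N$ has the antipodal action and $N>4q$ is fixed. The same notation is used for closed pairs. If the action on $Z$ is free, this is $\check{H}^*(Z/C_2)$ in degrees $<N$. Let $w$ be the generator of $H^1_{C_2}$ of a point.
\end{nota}

We use the standard properties of \v{C}ech cohomology of paracompact spaces, including excision and relative products for closed subspaces \cite[Chapter~6]{Spa66}.

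\begin{prop}\label{xi}
We have $w^k=0$ in $H^k_{C_2}(\D_k)$ for all $k\leq j$. For $1\leq k\leq j$, there are classes
\[\xi_+\in H^k_{C_2}(X_k,X_k^-),\qquad\xi_-\in H^k_{C_2}(X_k,X_k^+)\]
whose restrictions to $X_k^+$ and to $X_k^-$ respectively are equal to $w^k$.
\end{prop}

\begin{proof}
The case $k=0$ is trivial. Suppose that $w^{k-1}=0$ on $\D_{k-1}$. Cover $X_k^-\cap X_k^+$ by the closed sets $|g-h|\geq\frac12$ and $|g-h|\leq\frac12$. The first consists of two disjoint halves exchanged by $C_2$, so $w$ vanishes on it. On the second, we have $0<g,h<1$. It therefore maps equivariantly to $\D_{k-1}$, and $w^{k-1}$ vanishes on it. Thus $w^k=0$ on $X_k^-\cap X_k^+$.

It follows that $w^k$ lifts to $H^k_{C_2}(X_k^+,X_k^-\cap X_k^+)\cong H^k_{C_2}(X_k,X_k^-)$. This gives $\xi_+$, and $\xi_-$ is obtained in the same way. The evaluations $\D_k\to X_k$ at times $0$ and $1$ are equivariantly homotopic. They pull $\xi_+$ back to $0$ and to $w^k$. Hence $w^k=0$ on $\D_k$.
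\end{proof}

Let $T=\{(s,t)\mid0\leq s\leq t\leq1\}$. The formula $(\gamma,s,t)\mapsto(\gamma(s),\gamma(t))$ defines an equivariant map of pairs
\[\D\times(T,\partial T)\longrightarrow\big(X_j\times X_j,\;X_j^-\times X_j\cup X_j\times X_j^+\big).\]
Indeed, $\gamma(0)\in X_j^-$ and $\gamma(1)\in X_j^+$, and for $s=t$ the point $\gamma(s)$ lies in one of the two halves. The pullback of $\xi_+\times\xi_-$ is the product of the generator of $H^2(T,\partial T)$ with a unique class
\[\eta\in H^{2j-2}_{C_2}(\D).\]

\begin{prop}\label{eta}
The class $w^{q-5}\eta$ has degree $m$. Its pullback along $\theta\mapsto(U_\theta,U_{-\theta})$ is nonzero in $H^m(M/C_2)$.
\end{prop}

\begin{proof}
The degree is $(q-5)+(2q+2)=m$. For $p\in[-\frac12,\frac12]^{q-1}$, let
\[R_p=c\times c^2\times(c^2\circ c_{p_1})\times\dots\times(c^2\circ c_{p_{q-1}})\in\U_{j-1}.\]
If some $|p_d|$ equals $\frac12$, the supports of $R_p$ and $R_{-p}$ are disjoint. We thus have an equivariant map
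\[\lambda:\Sigma\longrightarrow X_j,\qquad(g,h,p)\longmapsto\big([R_p,c^2(g)],[R_{-p},c^2(h)]\big).\]
It takes $\Sigma^\pm$ to $X_j^\pm$, because $c$ is nondecreasing and $c(1-t)=1-c(t)$. Since the factors $\chi$ do not affect the self-map of the sphere, the pair $(U_\theta,U_{-\theta})$ is the path $\lambda\circ z_\theta$.

By the Thom isomorphism, $H^*_{C_2}(\Sigma,\Sigma^\mp)$ is a free module over the cohomology of a point, on a class $\nu_\pm$ of degree $q$. This class restricts to $w^q$ at the pole $P_\pm$. The class $\lambda^*\xi_\pm$ restricts to $w^j$ at this pole, so it equals $w^2\nu_\pm$. The pullback of $w^{q-5}\eta$ is therefore $w^{q-1}\eta'$, where $\eta'\in H^{2q-2}(M/C_2)$ is defined like $\eta$, from $\nu_+\times\nu_-$ and the paths $z_\theta$.

The class $w^{q-1}$ is the pullback of the top class along the bundle $M/C_2\to\mathbb{R}P^{q-1}$ given by $\pm\theta_2$. So it is Poincar\'e dual to a fiber. This fiber is the manifold $S^{q-1}\times S^{q-1}$ obtained by fixing $\theta_2$. It lifts to $M$, so the equivariant classes restrict to ordinary classes on it. Consequently, the value of $w^{q-1}\eta'$ on $[M/C_2]$ is the degree modulo $2$ of the map
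\begin{align*}
S^{q-1}\times S^{q-1}\times(T,\partial T)&\longrightarrow(\Sigma,\Sigma^-)\times(\Sigma,\Sigma^+),\\
(\theta_1,\theta_3,s,t)&\longmapsto(z_\theta(s),z_\theta(t)).
\end{align*}

Choose points $Q_+$ and $Q_-$ in the interiors of $\Sigma^+$ and $\Sigma^-$, both outside the meridian $\ell_{\theta_2}$. Suppose that $z_\theta(s)=Q_+$ and $z_\theta(t)=Q_-$ with $s\leq t$. Neither time lies in the middle third of $I$. They do not lie in the same third, since $z_\theta$ goes upwards during the first and the last. So $s$ lies in the first third and $t$ in the last. Then $(\theta_1,s)$ and $(\theta_3,t)$ are polar coordinates of $Q_+$ and $Q_-$. Thus $(Q_+,Q_-)$ has exactly one preimage, and the map is a local homeomorphism there. The degree is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kappa}]
By (F5), the class $w^{q-5}\eta$ is represented by a map $\D/C_2\to K$. The class $w$ vanishes on the double cover $\D$, and $q-5\geq1$. So the composite $\D\to K$ is null-homotopic. Since $\D$ is closed in $\U\times\U$, it extends to a map $\kappa$, by (F5) again. The last condition is Proposition~\ref{eta}.
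\end{proof}

\section{The main theorem}
\label{mainsection}

Let $L=\F[\U]$ be the free $\F$-vector space on $\U$ in $\Top$. Its topology is the quotient topology from $\coprod_r\U^r$. Let $L'=\Map(\U,K)$. The monoid $\U$ acts linearly on the right on both spaces: on $L$ by right multiplication, and on $L'$ by $(fu)(x)=f(ux)$. These are the free diagram on $\F$ and the cofree diagram on $K$.

The functors $\F[-]$ and $\Map(-,K)$ are enriched, so they preserve homotopies. Since $\U$ is contractible, the canonical maps
\begin{equation}\label{free}
L\longrightarrow\F\qquad\text{and}\qquad K\longrightarrow L'
\end{equation}
are homotopy equivalences. This is the comparison between free and constant diagrams which underlies \cite[Theorem~7.6]{Gau19}, together with its dual.

\begin{thm}\label{main}
Let $q\geq6$. There exists a connected Trimble $\omega$-groupoid $A$ whose only nontrivial homotopy groups are $\pi_{q+3}\cong\pi_{4q}\cong\mathbb{Z}/2$ and which has the following property. For all $n$ with $4q\leq n\leq\omega$ and all spaces $X$, the objects $\tau_nA$ and $\Pi_nX$ are not isomorphic in $\Ho(\Gpd_n)$.
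\end{thm}

\begin{proof}
Let $\kappa$ be given by Theorem~\ref{kappa}. Define a bilinear map $\langle-,-\rangle:L\times L\to L'$ on generators by
\[\langle u,v\rangle(x)=\kappa(ux,vx).\]
It is continuous because products preserve quotient maps in $\Top$. It satisfies $\langle\alpha u,\alpha'u\rangle=\langle\alpha,\alpha'\rangle u$. Hence $G=L\times L'$, with the law
\[(\alpha,f)(\alpha',f')=\big(\alpha+\alpha',\;f+f'+\langle\alpha,\alpha'\rangle\big),\]
is a group in $\Top$ on which $\U$ acts by endomorphisms.

Let $(u,v)\in\D$. Then $(u'ux,v'vx)\in\D$ for all $u',v',x\in\U$. Since $\kappa$ is symmetric on $\D$, we get $\langle\alpha u,\alpha'v\rangle=\langle\alpha'v,\alpha u\rangle$ for all $\alpha,\alpha'\in L$. This means that $yu$ and $y'v$ commute for all $y,y'\in G$.

Let $A$ be the groupoid given by Theorem~\ref{deloop}. By \eqref{free}, the space $G$ is homotopy equivalent to $\F\times K$. So the nontrivial homotopy groups of $A$ are $\pi_{j+1}\cong\mathbb{Z}/2$ and $\pi_{j+1+m}\cong\mathbb{Z}/2$, as announced.

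Since $G$ is an $m$-type, Theorem~\ref{phi}(4) identifies $\Phi(\Omega^{j+1}\tau_{4q}A)=\Phi\Pi_mG$ with $G$. Take $a=(\id,0)\in G$. The value of $\sq_{\tau_{4q}A}$ at $a$ is the image of $[M/C_2]$ under the map
\[\pm\theta\longmapsto(aU_\theta)(aU_{-\theta})=\big(U_\theta+U_{-\theta},\;\langle U_\theta,U_{-\theta}\rangle\big).\]
Its composite with the continuous map $(\alpha,f)\mapsto f(\id)$ from $G$ to $K$ is $\pm\theta\mapsto\kappa(U_\theta,U_{-\theta})$. By Theorem~\ref{kappa}, this composite is nonzero on $H_m$. Hence $\sq_{\tau_{4q}A}\neq0$.

By Corollary~\ref{invariance} and Theorem~\ref{vanish}, $\tau_{4q}A$ is not isomorphic to any $\Pi_{4q}X$ in $\Ho(\Gpd_{4q})$. For $n>4q$, the functor $\tau_{4q}$ preserves equivalences and takes $\tau_nA$ and $\Pi_nX$ to these two objects. The general case follows.
\end{proof}

\begin{cor}\label{count}
Let $24\leq n\leq\omega$. The functor from the homotopy category of $n$-types to $\Ho(\Gpd_n)$ induced by $\Pi_n$ is not essentially surjective. Moreover, no equivalence between these two categories preserves components and homotopy groups.
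\end{cor}

\begin{proof}
The first assertion is Theorem~\ref{main} for $q=6$. For the second, consider on both sides the connected objects whose only nontrivial homotopy groups are $\pi_9\cong\pi_{24}\cong\mathbb{Z}/2$. There are finitely many such homotopy types, because $H^{25}(K(\mathbb{Z}/2,9))$ is finite. Their images under $\Pi_n$ are pairwise nonisomorphic, because $\Phi\tau_{24}$ recovers them. Theorem~\ref{main} provides one more isomorphism class in $\Ho(\Gpd_n)$.
\end{proof}

\section{Concluding remarks}
\label{conclusion}

\subsection*{About contractible globular operads}
For finite $n$, the category $\Tr_n$ is the category of algebras of a contractible globular operad \cite{Che11}. This operad acts on the fundamental groupoids of spaces, and by Theorem~\ref{phi} the action retains the whole $n$-type. Corollary~\ref{count} shows that these properties together do not imply the homotopy hypothesis. Strict groupoids fail it because there are too few of them. Trimble groupoids fail it because there are too many: for $4q\leq n<\omega$, the groupoids $\tau_nA$ and $\Pi_n|\Phi\tau_nA|$ have equivalent classifying spaces and are not isomorphic in $\Ho(\Gpd_n)$.

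\subsection*{Toward lower dimensions}
The bound $24$ comes from the condition $q-5\geq1$ in the proof of Theorem~\ref{kappa}. We do not claim that it is optimal, and we do not determine the first dimension in which the hypothesis fails. The argument depends on the backward passage of the paths $z_\theta$. It therefore says nothing about variants of the definition in which $E$ is replaced by an operad of monotone maps.

\end{document}
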